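\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{corA}{Corollary A}
\newtheorem*{conj}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
\newcommand{\LL}{\mathcal L}
\newcommand{\Sing}{\mathfrak S}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Large fluctuations in the sphere problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $r(n)$ be the number of ways of writing $n$ as a sum of three squares. The sphere problem asks for the size of
\[
P(x)=\sum_{0\le n\le x} r(n)-\frac{4\pi}{3}x^{3/2},
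\]
the error made in counting the lattice points in a ball of radius $\sqrt x$ by its volume. Chen and Vinogradov showed in 1963 that $P(x)\ll x^{2/3+\epsilon}$. The exponent was lowered to $29/44$ by Chamizo and Iwaniec \cite{CI}, to $21/32$ by Heath-Brown \cite{HB}, and again very recently by Bellotti and Kerr \cite{BK}. The true exponent is expected to be $1/2$.

In the other direction, Szeg\H{o} \cite{Sz} proved in 1926 that $P(x)=\Omega_-(\sqrt{x\log x})$. Positive values proved more elusive: Adhikari and P\'etermann \cite{AP} obtained $\Omega_+(\sqrt x\log\log x)$, and Tsang \cite{Ts} reached $\Omega_+(\sqrt{x\log x})$ in 2000. These are the strongest lower bounds that we have found in print. They only exhibit values of the average size, since Jarn\'\i k \cite{Ja} showed that the mean square of $P$ over $[0,X]$ has order $X\log X$.

How much larger can $P(x)$ be? In the circle problem the extreme values are conjectured to exceed the root mean square by a factor $(\log x)^{1/4+o(1)}$, and Lamzouri \cite{La} has shown that the conjectured order is attained. In three dimensions we find much greater fluctuations. Throughout we put
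\[
\LL(x)=\exp\Bigl(\frac{\sqrt{\log x}}{\log\log x}\Bigr).
\]

\begin{corA}
As $X\to\infty$ we have
\[
\max_{X\le x\le 2X}|P(x)|\ \ge\ \sqrt X\,\LL(X)^{2+o(1)}.
\]
\end{corA}

These values occur near integers with many small prime factors. Roughly speaking, each squarefree divisor $q\equiv3\pmod 4$ of $n$ adds about $q^{-1/2}$ to $P(n)/\sqrt n$, and these contributions all have the same sign. The largest value of $\sum_{q\mid n}q^{-1/2}$ for $n\le X$ is $\LL(X)^{2+o(1)}$, by a theorem of Gronwall \cite{Gr}. So the constant $2$ in Corollary A is the most that this phenomenon can give. To reach it we must work with the multiples of a modulus as large as $X^{1-\epsilon}$. We know of no other source of values this large, and so we propose the following.

\begin{conj}
As $X\to\infty$ we have $\max_{x\le X}|P(x)|=\sqrt X\,\LL(X)^{2+o(1)}$.
\end{conj}

Only the lower bound is proved here. The upper bound would of course settle the exponent in the sphere problem. We shall also estimate how often large values occur, and show that both signs occur when the constant $2$ is replaced by any number below $\s!$

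\end{document}

**The text above broke off through a typing error. The complete paper follows.**

```latex
\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{corA}{Corollary A}
\newtheorem*{conj}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
\newcommand{\LL}{\mathcal L}
\newcommand{\Sing}{\mathfrak S}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Large fluctuations in the sphere problem}

\begin{document}
\maketitle

\section*{Introduction}

Let $r(n)$ be the number of ways of writing $n$ as a sum of three squares. The
sphere problem asks for the size of
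\[
P(x)=\sum_{0\le n\le x} r(n)-\frac{4\pi}{3}x^{3/2},
\]
the error made in counting the lattice points in a ball of radius $\sqrt x$ by
its volume. Chen and Vinogradov showed in 1963 that $P(x)\ll x^{2/3+\epsilon}$.
The exponent was lowered to $29/44$ by Chamizo and Iwaniec \cite{CI}, to $21/32$
by Heath-Brown \cite{HB}, and again very recently by Bellotti and Kerr
\cite{BK}. The true exponent is expected to be $1/2$.

In the other direction, Szeg\H{o} \cite{Sz} proved in 1926 that
$P(x)=\Omega_-(\sqrt{x\log x})$. Positive values took longer: Adhikari and
P\'etermann \cite{AP} obtained $\Omega_+(\sqrt x\log\log x)$, and Tsang
\cite{Ts} reached $\Omega_+(\sqrt{x\log x})$ in 2000. These are the strongest
lower bounds that we have found in print. They only exhibit values of the
average size, since Jarn\'\i k \cite{Ja} showed that the mean square of $P$ over
$[0,X]$ has order $X\log X$.

How much larger can $P(x)$ be? In the circle problem the extreme values are
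conjectured to exceed the root mean square by a factor $(\log x)^{1/4+o(1)}$,
and Lamzouri \cite{La} has shown that the conjectured order is attained. In
three dimensions the fluctuations are much greater. Throughout we put
\[
\LL(x)=\exp\Bigl(\frac{\sqrt{\log x}}{\log\log x}\Bigr).
\]

\begin{corA}
As $X\to\infty$ we have
\[
\max_{X\le x\le 2X}|P(x)|\ \ge\ \sqrt X\,\LL(X)^{2+o(1)}.
\]
\end{corA}

These values occur near integers with many small prime factors. Roughly
speaking, each squarefree divisor $q\equiv3\pmod 4$ of $n$ adds about $q^{-1/2}$
to $P(n)/\sqrt n$, and these contributions all have the same sign. By a theorem
of Gronwall \cite{Gr}, the largest value of $\sum_{q\mid n}q^{-1/2}$ for
$n\le X$ is $\LL(X)^{2+o(1)}$. So the constant $2$ in Corollary A is the most
that this phenomenon can give. To reach it we must work with the multiples of a
modulus as large as $X^{1-\epsilon}$. We know of no other source of values this
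large, and so we propose the following.

\begin{conj}
As $X\to\infty$ we have $\max_{x\le X}|P(x)|=\sqrt X\,\LL(X)^{2+o(1)}$.
\end{conj}

Only the lower bound is proved here; the upper bound would settle the exponent
in the sphere problem. We shall also estimate how often large values occur, and
show that both signs occur when the constant $2$ is replaced by any number below
$\sqrt3$.

\section{Statement of results}

Our main theorem counts the large values of $P$, at every level from $\log X$ up
to the conjectured maximum.

\begin{theorem}\label{T1}
Fix $0<c<2$. Uniformly for $\log X\le V\le\LL(X)^c$, the number of integers
$n\in[X,2X]$ with $|P(n)|\ge V\sqrt n$ is at least
\[
X\exp\bigl(-(1+o(1))(\log V\log\log V)^2\bigr)
\]
as $X\to\infty$. In particular, at least $X^{1-c^2/4+o(1)}$ integers
$n\in[X,2X]$ satisfy $|P(n)|\ge\sqrt n\,\LL(X)^c$.
\end{theorem}

Corollary A follows on letting $c$ tend to $2$. Theorem \ref{T1} also shows that
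the high moments of $P(n)/\sqrt n$ are far larger than those of a Gaussian
variable of variance $\asymp\log X$, whose $k$-th absolute moment is
$\exp(O(k\log\log X))$ in the range below.

\begin{corollary}\label{C1}
Uniformly for $(\log\log X)^2\le k\le\sqrt{\log X}$ we have
\[
\frac1X\sum_{X\le n\le2X}\Bigl|\frac{P(n)}{\sqrt n}\Bigr|^k
\ \ge\ \exp\Bigl(\bigl(\tfrac14+o(1)\bigr)\frac{k^2}{\log^2k}\Bigr).
\]
\end{corollary}

The proof of Theorem \ref{T1} shows that $P$ changes by a large amount within a
short interval, and so it does not determine the sign of the large value. A
different argument allows us to prescribe the sign.

\begin{theorem}\label{T2}
For every fixed $0<c<\sqrt3$ we have
\[
\limsup_{x\to\infty}\frac{P(x)}{\sqrt x\,\LL(x)^c}=+\infty
\qquad\text{and}\qquad
\liminf_{x\to\infty}\frac{P(x)}{\sqrt x\,\LL(x)^c}=-\infty.
\]
\end{theorem}

\begin{remark}
All of these results are unconditional. We expect Theorem \ref{T2} to hold for
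every $c<2$, but have not been able to prove this.
\end{remark}

\section{Plan of the proofs}

Write $e(t)=e^{2\pi it}$. For $(a,q)=1$ let $G(a,q)=\sum_{u\bmod q}e(au^2/q)$.
We recall that
\begin{equation}\label{gaussbound}
\Bigl|\sum_{u\bmod q}e\Bigl(\frac{au^2+ku}{q}\Bigr)\Bigr|\le\sqrt{2q}
\qquad\text{for every integer }k,
\end{equation}
and that for odd $q$
\begin{equation}\label{gauss}
G(a,q)=\varepsilon_q\,\chi_q(a)\sqrt q,\qquad\text{where }\chi_q(a)=\leg aq .
\end{equation}
Here $\varepsilon_q=1$ if $q\equiv1\pmod4$, and $\varepsilon_q=i$ if
$q\equiv3\pmod4$. Put
\[
A_q(n)=\sum_{\substack{a\bmod q\\(a,q)=1}}\Bigl(\frac{G(a,q)}q\Bigr)^3
e\Bigl(-\frac{an}q\Bigr).
\]
This is a multiplicative function of $q$, and \eqref{gaussbound} and
\eqref{gauss} give
\begin{equation}\label{Aq}
|A_q(n)|\le\frac3{\sqrt q}\quad\text{for all }q,\qquad
A_q(n)=\frac{\chi_q(-n)}q\quad\text{for odd squarefree }q.
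\end{equation}
If $p\nmid2n$ and $j\ge2$ then $A_{p^j}(n)=0$, because $G(a,p^j)$ depends only
on $a\bmod p$. The singular series gives an exact formula for $r(n)$ (see
Bateman \cite{Ba}): for $n\ge1$,
\begin{equation}\label{exact}
r(n)=2\pi\sqrt n\,\Sing(n),\qquad\text{where }
\Sing(n)=\prod_p\sum_{j\ge0}A_{p^j}(n),
\end{equation}
the product being taken over the primes in increasing order.

Let $y$ be large. Throughout the paper we write
\[
Q=\prod_{2<p\le y}p=e^{(1+o(1))y},\qquad U=\lceil e^{6\sqrt y}\rceil,
\]
and
\[
W_+=\frac1\pi\sum_{\substack{q\mid Q\\q\equiv3\ (4)}}\frac{L(1,\chi_q)}{\sqrt q},
\qquad
W_-=\frac1\pi\sum_{\substack{q\mid Q\\q\equiv3\ (8)}}\frac{L(1,\chi_q)}{\sqrt q}.
\]
When $n$ is averaged over a residue class $b\bmod Q$, only the divisors of $Q$
should contribute to the singular series, leaving $\sum_{q\mid Q}\chi_q(-b)/q$.
The corresponding model for $P(x)/(2\pi\sqrt x)$ is a combination of partial
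sums of real characters, and has period $Q$. At the points $0$ and $Q/2$ these
partial sums are given by Dirichlet's formulae for $L(1,\chi_q)$, and the model
takes the values $W_+$ and $-2W_-$ there. In \S3 we show that both are large.

It remains to compare $P$ with its model. For Theorem \ref{T1} we take $Q$ as
large as $X^{1-\epsilon}$, so that only about $X^\epsilon$ multiples of $Q$ are
available. In \S4 we show that, near almost all of them, the singular series can
be truncated after $X^{o(1)}$ terms. The averaging is then elementary, and is
carried out in \S5. For Theorem \ref{T2} we need to average $P$ itself against a
non-negative weight. We do this in \S6 by means of the theta function, which
limits us to $Q\le X^{3/4-\epsilon}$.

Averaging an error term over a progression with a highly composite modulus is a
classical device. It was used for Euler's function by Erd\H{o}s and Shapiro
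\cite{ES} and by Montgomery \cite{Mo2}, for lattice points by Adhikari and
P\'etermann \cite{AP}, and for primes in short intervals by Maier \cite{Ma}.
Chamizo and Iwaniec \cite{CI} used the link between $r(n)$ and $L(1,\chi)$ to
count lattice points in thin shells. The use of zero-density estimates to
truncate $L(1,\chi)$ is also well known; see for instance Elliott \cite{El}.

\section{Sums over the divisors of $Q$}

We first check that the divisors of $Q$ beyond $U$ are negligible.

\begin{lemma}\label{tail}
We have $\sum_{q\mid Q,\ q>U}q^{-1/2}\log q\ll1$.
\end{lemma}

\begin{proof}
We use Rankin's trick, inserting the factor $(q/U)^{1/\log y}$. By the prime
number theorem,
\begin{equation}\label{primesum}
\sum_{p\le y}\frac1{\sqrt p}=(2+o(1))\frac{\sqrt y}{\log y}.
\end{equation}
Hence the sum is at most
\[
(\log Q)\,U^{-1/\log y}\prod_{p\le y}\Bigl(1+\frac e{\sqrt p}\Bigr)
\le\exp\Bigl((2e-6+o(1))\frac{\sqrt y}{\log y}\Bigr),
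\]
and $2e<6$.
\end{proof}

\begin{lemma}\label{Wlarge}
As $y\to\infty$ we have
$W_+\ge W_-\ge\exp\bigl((2+o(1))\sqrt y/\log y\bigr)$.
\end{lemma}

\begin{proof}
For the divisors $q>1$ of $Q$, the characters $\chi_q$ are real, primitive and
distinct, and $L(1,\chi_q)>0$. This gives the first inequality.

By Page's theorem there is an absolute constant $c_0>0$ such that at most one of
the functions $L(s,\chi_q)$ has a real zero exceeding $1-c_0/\log Q$. Moreover
$L(1,\chi_q)\gg1/\log q$ unless $L(s,\chi_q)$ has an exceptional real zero
$\beta$, in which case $L(1,\chi_q)\gg1-\beta$. (Both facts are in
\cite[Chapter 11]{MV}.) Therefore $L(1,\chi_q)\gg1/y$ for all but at most one of
these $q$.

Every divisor $q'$ of $Q/105$ has a multiple $eq'\equiv3\pmod8$ with
$e\in\{1,3,5,7\}$. It follows that
\[
W_-\gg\frac1y\Bigl(\frac1{\sqrt7}\prod_{7<p\le y}\Bigl(1+\frac1{\sqrt p}\Bigr)
-1\Bigr),
\]
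and \eqref{primesum} completes the proof.
\end{proof}

\section{Truncating the singular series}

Fix $0<\eta\le1/100$, and let $X$ be large. In this section implied constants
may depend on $\eta$. We call a squarefree integer $1\le d\le2X$ \emph{bad} if
the $L$-function of the quadratic character attached to $\mathbb Q(\sqrt{-d})$
has a zero with $\Re s\ge1-\eta$ and $|\Im s|\le X$. An integer $n\in[X,2X]$ is
\emph{exceptional} if $n=dk^2$ with $d$ bad.

Montgomery's zero-density theorem \cite[Theorem 12.2]{Mo1} states that, for
$4/5\le\sigma\le1$, the $L$-functions of the primitive characters of conductor
at most $R$ have
\[
\ll(R^2T)^{2(1-\sigma)/\sigma}(\log RT)^{14}
\]
zeros in all with $\Re s\ge\sigma$ and $|\Im s|\le T$. Taking $R=8X$ and $T=X$,
we see that there are $O(X^{10\eta})$ bad $d$. The exceptional integers might
still greatly outnumber the multiples of $Q$. The next lemma shows that they
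cannot cluster around those multiples.

\begin{lemma}\label{few}
Suppose that $y\le\log X$, $Q\le X$ and $1\le H\le X^{o(1)}$. The number of
integers $m$ for which $Qm+b$ is exceptional for some integer $|b|\le H$ is at
most $X^{10\eta+o(1)}\sqrt{X/Q}$.
\end{lemma}

\begin{proof}
Fix $b$ and a bad $d$, and put $g=(d,Q)$. If $Qm+b=dk^2\le2X$ with $k\ge1$, then
$k\le\sqrt{2X/g}$, and $k$ determines $m$. Since $Q$ is squarefree, $d$ is
invertible modulo $Q/g$. So the congruence $dk^2\equiv b$ confines $k$ to at
most $2^{\pi(y)}=X^{o(1)}$ classes modulo $Q/g$. Each class contains at most
\[
1+\frac{\sqrt{2Xg}}Q\ll\sqrt{X/Q}
\]
such $k$. We now sum over $b$ and $d$.
\end{proof}

For the remaining integers we use the following result of Granville and
Soundararajan \cite[Lemma 8.2]{GS}.

\begin{lemma}\label{GSlemma}
Let $\chi$ be a non-principal character modulo $q$, let $Y\ge2$, and let
$s=\sigma+it$ with $\frac12\le\sigma_0<\sigma$ and $|t|\le2q$. Assume that
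$L(z,\chi)\ne0$ whenever $\sigma_0\le\Re z\le1$ and $|\Im z-t|\le Y+3$. Then,
with $\sigma_1=\min(\frac{\sigma+\sigma_0}2,\sigma_0+\frac1{\log Y})$,
\[
\log L(s,\chi)=\sum_{2\le l\le Y}\frac{\Lambda(l)\chi(l)}{l^s\log l}
+O\Bigl(\frac{Y^{\sigma_1-\sigma}\log q}{(\sigma_1-\sigma_0)^2}\Bigr).
\]
\end{lemma}

Define
\[
\Sing_Z(n)=\sum_{q\ge1}A_q(n)e^{-q/Z}.
\]

\begin{lemma}\label{trunc}
If $n\in[X,2X]$ is not exceptional and $2\le Z\le\sqrt X$, then
\[
\Sing(n)=\Sing_Z(n)+O\bigl(Z^{-1/\log\log X}\log^2X\bigr).
\]
\end{lemma}

\begin{proof}
Put $\delta=1/\log\log X$. Let $\chi=\bigl(\frac{-4n}{\cdot}\bigr)$, a
non-principal character modulo $4n$ which is induced by the character of
$\mathbb Q(\sqrt{-n})$. By the evaluations in \S2, for $\Re s>0$ we have
\[
D(s):=\sum_{q\ge1}\frac{A_q(n)}{q^s}
=\frac{L(1+s,\chi)}{L(2+2s,\chi^2)}
\prod_{p\mid2n}\sum_{j\ge0}\frac{A_{p^j}(n)}{p^{js}}.
\]
The right side is holomorphic for $\Re s>-1/2$, and $D(0)=\Sing(n)$. We claim
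that
\begin{equation}\label{Dbound}
D(s)\ll\log X\qquad\text{for }-\delta\le\Re s\le1,\quad|\Im s|\le\log X.
\end{equation}

To see this, apply Lemma \ref{GSlemma} at the point $1+s$, with
$\sigma_0=1-\eta$ and $Y=(\log X)^{4/\eta}$. The error term there is $O(1)$, and
$Y^\delta\ll1$, so that
\[
|\log L(1+s,\chi)|\ll\log\log Y\ll\log\log\log X.
\]
The factor $1/L(2+2s,\chi^2)$ is bounded, as is the factor at $p=2$. For odd
$p\mid n$ we have $A_p(n)=0$, and so by \eqref{Aq} the factor at $p$ is
$1+O(p^{-1+2\delta})$. Since $n$ has $O(\log X)$ prime factors,
\[
\sum_{p\mid n}p^{-1+2\delta}\ll\sum_{p\le\log X}\frac1p+1\ll\log\log\log X.
\]
Thus $|D(s)|\le(\log\log X)^{O(1)}$, which gives \eqref{Dbound}.

By Mellin inversion,
\[
\Sing_Z(n)=\frac1{2\pi i}\int_{1-i\infty}^{1+i\infty}D(s)\Gamma(s)Z^s\,ds.
\]
We move the part of the contour with $|\Im s|\le\log X$ to the line
$\Re s=-\delta$, collecting the residue $\Sing(n)$ at $s=0$. The new vertical
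segment contributes $O(\delta^{-1}Z^{-\delta}\log X)$. On the rest of the
contour we have $\Gamma(s)\ll e^{-|\Im s|}$ and $D(s)\ll\log X$, since $D$ is
bounded on $\Re s=1$. That part therefore contributes
$O(ZX^{-1}\log X)$, which is also acceptable.
\end{proof}

\section{The largest values: proofs of Theorem \ref{T1} and Corollary \ref{C1}}

Fix $0<\epsilon<1$ and take $\eta=\epsilon/100$. Implied constants may depend on
$\epsilon$. We suppose that
\begin{equation}\label{yrange}
(\log\log X)^2\le y\le(1-\epsilon)\log X,
\end{equation}
and we put
\[
H=U^3,\qquad Z=H^{2\log\log X}.
\]
Then $H\ge(\log X)^{18}$ and $\log Z\ll\sqrt y\log\log X$, so that
$H,Z=X^{o(1)}$.

Let $\mathcal M$ be the set of integers $m$ with $\frac43X\le Qm\le\frac53X$,
and let $M=|\mathcal M|$. Thus $M\sim X/(3Q)$, and $M\ge X^{\epsilon/2}$ for
large $X$. To compare the values of $r(n)$ on the two sides of an integer $x$,
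we set
\[
\kappa(b)=-\tfrac12\sgn(b)\Bigl(1-\frac{|b|}H\Bigr),\qquad
T(x)=\sum_{|b|\le H}\kappa(b)\Sing(x+b).
\]
We define $T_Z(x)$ in the same way, with $\Sing_Z$ in place of $\Sing$.

\begin{lemma}\label{mean}
We have $\displaystyle\frac1M\sum_{m\in\mathcal M}T_Z(Qm)=W_++O(1)$.
\end{lemma}

\begin{proof}
If $q\nmid Q$ and $(a,q)=1$, then $aQ/q$ is not an integer, and so
$|\sum_{m\in\mathcal M}e(-aQm/q)|\le q$. Hence the mean of $A_q(Qm+b)$ over
$\mathcal M$ is $O(\sqrt q/M)$. These $q$ contribute $O(HZ^{3/2}/M)=O(1)$ in
total.

If $q\mid Q$ then $A_q(Qm+b)=\chi_q(-b)/q$. As $\kappa$ is odd, the divisors
$q\equiv1\pmod4$, including $q=1$, contribute nothing. So our mean equals
\[
\sum_{\substack{q\mid Q\\q\equiv3\ (4)}}\frac{e^{-q/Z}}q\,C_q+O(1),
\]
where
\[
C_q=\sum_{1\le b\le H}\Bigl(1-\frac bH\Bigr)\chi_q(b)
=\frac1H\int_0^H\sum_{1\le b\le t}\chi_q(b)\,dt.
\]
The P\'olya--Vinogradov inequality gives $C_q\ll\sqrt q\log q$, and so the terms
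with $q>U$ contribute $O(1)$ by Lemma \ref{tail}.

Now let $q\le U$. The integrand has period $q$ and is bounded by $q$. By
Dirichlet's formula for an odd real primitive character, its mean over a period
is
\[
-\frac1q\sum_{b=1}^{q}b\,\chi_q(b)=\frac{\sqrt q}\pi L(1,\chi_q).
\]
Therefore $C_q=\sqrt q\,L(1,\chi_q)/\pi+O(q^2/H)$, and the terms with $q\le U$
contribute
\[
\frac1\pi\sum_{\substack{q\mid Q,\ q\le U\\q\equiv3\ (4)}}
\frac{L(1,\chi_q)}{\sqrt q}+O\Bigl(\frac{U^2}H+\frac{U^2}Z\Bigr).
\]
Since $L(1,\chi_q)\ll\log q$, Lemma \ref{tail} shows that this is $W_++O(1)$.
\end{proof}

\begin{prop}\label{many}
If \eqref{yrange} holds and $X$ is large, then at least $X/(7QZ)$ integers
$n\in[X,2X]$ satisfy $|P(n)|\ge\frac12W_+\sqrt n$.
\end{prop}

\begin{proof}
By \eqref{Aq} we have $T_Z(x)\ll H\sqrt Z$, so that $|T_Z(x)|\le Z$ for large
$X$. As $W_+\to\infty$, Lemma \ref{mean} implies that $T_Z(Qm)\ge W_+/2$ for at
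least $M/Z$ values $m\in\mathcal M$.

We discard those $m$ for which some $Qm+b$ with $|b|\le H$ is exceptional. By
Lemma \ref{few} they number at most
$X^{\epsilon/10+o(1)}\sqrt M\le MX^{-\epsilon/10}$, and so at least $M/(2Z)$
values of $m$ remain. Let $x=Qm$ for one of them. Since
$Z^{-1/\log\log X}=H^{-2}$, Lemma \ref{trunc} gives
\begin{equation}\label{Tbig}
T(x)=T_Z(x)+O(H^{-1}\log^2X)\ge\tfrac12W_+-O(1).
\end{equation}

On the other hand $r(n)=P(n)-P(n-1)+2\pi\sqrt n+O(n^{-1/2})$. Put
$c_b=\kappa(b)/(2\pi\sqrt{x+b})$, and note that $c_{\pm H}=0$ and
$\sum_b\kappa(b)=0$. By \eqref{exact} and partial summation,
\[
T(x)=\sum_{-H\le b<H}(c_b-c_{b+1})P(x+b)+O(H/X).
\]
The total variation of $\kappa$ is at most $2$, so that
\[
\sum_{-H\le b<H}|c_b-c_{b+1}|\le\frac{1+o(1)}{\pi\sqrt x}\le\frac1{2\sqrt{x+H}}.
\]
Comparing with \eqref{Tbig}, we find an integer $n$ with $|n-x|\le H$ and
\[
\frac{|P(n)|}{\sqrt n}\ge W_+-O(1)\ge\tfrac12W_+.
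\]
This $n$ lies in $[X,2X]$. Different values of $m$ give different $n$, because
$Q>2H$ for large $y$. Finally $M/(2Z)\ge X/(7QZ)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\epsilon>0$ be so small that $(1+\epsilon)c^2/4<1-\epsilon$, and take
\[
y=(1+\epsilon)(\log V\log\log V)^2.
\]
The upper bound on $V$ gives $y\le(1+\epsilon)(c^2/4+o(1))\log X$. The lower
bound on $V$ gives $\sqrt y/\log\log X\to\infty$. Thus \eqref{yrange} holds, and
$\log Z=o(y)$.

Since $\log y\sim2\log\log V$, Lemma \ref{Wlarge} gives
$W_+\ge V^{\sqrt{1+\epsilon}+o(1)}\ge2V$. Proposition \ref{many} now supplies at
least
\[
\frac X{7QZ}=Xe^{-(1+o(1))y}
\]
integers $n\in[X,2X]$ with $|P(n)|\ge V\sqrt n$. As $\epsilon$ may be taken
arbitrarily small, this proves the first assertion. The second is the case
$V=\LL(X)^c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Take $V=\exp(k/(2\log^2k))$, which lies between $\log X$ and $\LL(X)$ for large
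$X$. Then $\log V\log\log V\sim k/(2\log k)$. By Theorem \ref{T1} the moment is
at least
\[
V^k\exp\Bigl(-(1+o(1))\frac{k^2}{4\log^2k}\Bigr)
=\exp\Bigl((1+o(1))\frac{k^2}{4\log^2k}\Bigr).\qedhere
\]
\end{proof}

\section{Values of either sign: proof of Theorem \ref{T2}}

For $\Im z>0$ let $\theta(z)=\sum_{n\in\mathbb Z}e(n^2z)$, so that
$\theta(z)^3=\sum_{n\ge0}r(n)e(nz)$. Integrating by parts, we obtain
\[
\Phi(z):=\int_0^\infty P(x)e(xz)\,dx
=\frac{\theta(z)^3-(-2iz)^{-3/2}}{-2\pi iz}.
\]
We need the usual approximation to $\theta$ near a rational number.

\begin{lemma}\label{theta}
Let $(a,q)=1$ and $1\le q\le\sqrt X$, and let $\tau=\beta+i/X$ with
$|\beta|\le1/(q\sqrt X)$. Then
\[
\theta\Bigl(\frac aq+\tau\Bigr)=(-2i\tau)^{-1/2}\Bigl(\frac{G(a,q)}q
+O\Bigl(\frac1{\sqrt q}\exp\Bigl(-\frac1{q^2X|\tau|^2}\Bigr)\Bigr)\Bigr).
\]
In particular $\theta(a/q+\tau)\ll(q|\tau|)^{-1/2}$.
\end{lemma}

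\begin{proof}
Poisson summation in each residue class modulo $q$ gives
\[
\theta\Bigl(\frac aq+\tau\Bigr)=\frac{(-2i\tau)^{-1/2}}q
\sum_{k\in\mathbb Z}e\Bigl(-\frac{k^2}{4q^2\tau}\Bigr)
\sum_{u\bmod q}e\Bigl(\frac{au^2+ku}q\Bigr).
\]
The first exponential has modulus $e^{-\pi k^2\lambda/2}$, where
$\lambda=1/(q^2X|\tau|^2)\ge1/2$. The lemma follows from \eqref{gaussbound}.
\end{proof}

Our weights are the Fej\'er kernels
\[
w_\pm(x)=\sum_{|j|<QU}\Bigl(1-\frac{|j|}{QU}\Bigr)(\pm1)^j\,
e\Bigl(\frac{jx}Q\Bigr).
\]
They are non-negative, with period $Q$ and mean $1$. The weight $w_+$ is
concentrated near $0\bmod Q$, and $w_-$ near $Q/2\bmod Q$. Put
\[
I_\pm=\int_0^\infty P(x)w_\pm(x)e^{-2\pi x/X}\,dx.
\]

\begin{prop}\label{signs}
Fix $0<\vartheta<3/4$, and let $y=\vartheta\log X$. Then
\[
I_+=(X/2)^{3/2}\bigl(W_++O(1)\bigr)
\qquad\text{and}\qquad
I_-=(X/2)^{3/2}\bigl(-2W_-+O(1)\bigr).
\]
\end{prop}

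\begin{proof}
We have $U=X^{o(1)}$ and $Q=X^{\vartheta+o(1)}$, so that any error of size
$X^{5/4}+QX^{3/4+o(1)}$ is acceptable. Writing $z_j=j/Q+i/X$, we have
\begin{equation}\label{Isum}
I_\pm=\sum_{|j|<QU}\Bigl(1-\frac{|j|}{QU}\Bigr)(\pm1)^j\,\Phi(z_j).
\end{equation}

First suppose that $|j|\le Q/\sqrt X$. Lemma \ref{theta} with $a/q=0/1$ gives
\[
\Phi(z_j)\ll|z_j|^{-5/2}\exp\bigl(-1/(X|z_j|^2)\bigr)\ll X^{5/4}.
\]
These $j$ contribute $O(X^{5/4}+QX^{3/4})$. For the other $j$ we may replace
$\Phi(z_j)$ by $\theta(z_j)^3/(-2\pi iz_j)$, at a total cost
\[
\ll\sum_{|j|>Q/\sqrt X}(Q/|j|)^{5/2}\ll X^{5/4}+QX^{3/4}.
\]

For each $j$ with $Q/\sqrt X<|j|<QU$, Dirichlet's theorem provides a reduced
fraction $a/q$ with $q\le\sqrt X$ and $|j/Q-a/q|\le1/(q\sqrt X)$. We take
$a/q=j/Q$ whenever the reduced denominator of $j/Q$ is at most $\sqrt X$. In all
cases $1\le|a|\le X$ and $|z_j|\ge|a|/(2q)$. Put $h=qj-aQ$, so that
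$|h|\le Q/\sqrt X$.

Consider the terms with $h\ne0$. Here $\tau=z_j-a/q$ satisfies
$q|\tau|\ge\max(q/X,|h|/Q)$, and so Lemma \ref{theta} gives
\[
\frac{|\theta(z_j)|^3}{|z_j|}
\ll\frac q{|a|}\cdot\frac Xq\Bigl(\frac Q{|h|}\Bigr)^{1/2}
=\frac X{|a|}\Bigl(\frac Q{|h|}\Bigr)^{1/2}.
\]
Given $a$ and $h$, the integer $j$ divides $aQ+h=qj$, which is non-zero and at
most $X^2$ in size. There are therefore at most $X^{o(1)}$ choices for $j$.
Summing over $a$ and $h$, we see that these terms contribute at most
\[
X^{1+o(1)}Q^{1/2}(Q/\sqrt X)^{1/2}=QX^{3/4+o(1)}.
\]

We are left with the terms for which $j/Q=a/q$, where $q\mid Q$ and
$q\le\sqrt X$. By Lemmas \ref{theta} and \ref{tail}, those with $q>U$ contribute
\[
\ll\sum_{q\mid Q,\ q>U}\Bigl(\frac Xq\Bigr)^{3/2}\sum_{1\le a<qU}\frac qa
\ll X^{3/2}\sum_{q\mid Q,\ q>U}\frac{\log q}{\sqrt q}\ll X^{3/2}.
\]

For $q\le U$, every reduced fraction $a/q$ with $0<|a|<qU$ occurs, since
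$1/U>1/\sqrt X$. Lemma \ref{theta} and \eqref{gauss} give
\[
\frac{\theta(a/q+i/X)^3}{-2\pi i(a/q+i/X)}
=\Bigl(\frac X2\Bigr)^{3/2}
\frac{\overline{\varepsilon}_q\,\chi_q(a)}{-2\pi ia\sqrt q}
\Bigl(1+O\Bigl(\frac UX\Bigr)\Bigr),
\]
and the error terms contribute at most $X^{1/2+o(1)}$ to \eqref{Isum}. As $Q/q$
is odd we have $(\pm1)^j=(\pm1)^a$. The main terms for $a$ and $-a$ cancel when
$q\equiv1\pmod4$. They are equal when $q\equiv3\pmod4$, and then
$\overline{\varepsilon}_q=-i$. Hence
\[
\frac{I_\pm}{(X/2)^{3/2}}
=\frac1\pi\sum_{\substack{q\mid Q,\ q\le U\\q\equiv3\ (4)}}\frac1{\sqrt q}
\sum_{1\le a<qU}\Bigl(1-\frac a{qU}\Bigr)\frac{(\pm1)^a\chi_q(a)}a+O(1).
\]

The partial sums of $(\pm1)^a\chi_q(a)$ are $O(q)$. So the inner sum differs by
$O(1/U)$ from the complete series $\sum_{a\ge1}(\pm1)^a\chi_q(a)/a$. With the
upper sign this series is $L(1,\chi_q)$. With the lower sign it is
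\[
(\chi_q(2)-1)L(1,\chi_q)=
\begin{cases}
-2L(1,\chi_q)&\text{if }q\equiv3\pmod8,\\
0&\text{if }q\equiv7\pmod8.
\end{cases}
\]
Finally, Lemma \ref{tail} allows us to restore the divisors $q>U$ with an error
$O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Choose $\vartheta<3/4$ with $2\sqrt\vartheta>c$. By Proposition \ref{signs} and
Lemma \ref{Wlarge}, for either choice of sign,
\begin{equation}\label{Ilower}
\pm I_\pm\ge X^{3/2}\LL(X)^{2\sqrt\vartheta+o(1)}.
\end{equation}
If the theorem failed for one of the signs, there would be a constant $K>0$ with
\[
\pm P(x)\le K(1+\sqrt x)\LL(x+16)^c\qquad\text{for all }x\ge0.
\]
Now $w_\pm$ is non-negative, and its integral over any interval of length $Q$ is
$Q\le X$. Splitting the range of integration into such intervals, we obtain
\[
\pm I_\pm\le K\int_0^\infty(1+\sqrt x)\LL(x+16)^cw_\pm(x)e^{-2\pi x/X}\,dx
\le X^{3/2}\LL(X)^{c+o(1)}.
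\]
Here we used that $\LL(x+16)\le\LL(X)^{1+o(1)}$ for $x\le X\log^2X$, while the
larger $x$ contribute $O(1)$. This contradicts \eqref{Ilower} when $X$ is large.
\end{proof}

\end{document}
```
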